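# Seymour's bound on fractional cycle packing in digraphs is tight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $n$-vertex digraphs of girth $\Omega(\log n\log\log n)$ in which every feedback vertex set has at least $n/2$ vertices. Hence the $\log\log$ factor in Seymour's 1995 theorem on fractional cycle packing is necessary. This determines, up to constant factors, the integrality gaps of directed feedback vertex set and feedback arc set, and the optimal loss of directed low-diameter decompositions. It also improves the lower bound on the Erdős–Pósa function for directed cycles.

## 1. Introduction

All cycles are directed, and the girth is the length of a shortest cycle. For a digraph, let $\tau$ be the minimum size of a feedback vertex set and $\nu$ the maximum number of vertex-disjoint cycles. Let $\tau^*$ be the minimum total of nonnegative vertex weights that give every cycle weight at least 1. Then $\nu\le\tau^*\le\tau$.

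### Previous results

- **Integrality gap.** Seymour [Sey95] proved that $\tau^*\le k$ implies $\tau=O(k\log k\log\log k)$. Even, Naor, Schieber and Sudan [ENSS98] gave corresponding $O(\log n\log\log n)$ rounding algorithms for weighted feedback vertex and arc sets. The best lower bound was $\Omega(k\log k)$, from expanders of large girth (see [Sey95]).
- **Erdős–Pósa function.** Reed, Robertson, Seymour and Thomas [RRST96] proved that $\tau$ is bounded by a function of $\nu$. The best lower bound on that function was $\Omega(\nu\log\nu)$, credited to Alon. See [GSS26] for a recent account.
- **Low-diameter decompositions.** A directed low-diameter decomposition with parameter $\Delta$ and loss $L$ is a random arc set containing each arc $e$ with probability at most $L\cdot\operatorname{length}(e)/\Delta$. After its removal, any two vertices in one strong component must be within distance $\Delta$ of each other in the original digraph. Bringmann, Fischer, Haeupler and Latypov [BFHL25] improved the loss $O(\log^2 n)$ of [BNW22] to $O(\log n\log\log n)$. The best lower bound was the undirected one, $\Omega(\log n)$. The possibility that the extra factor is necessary is raised in [HHWZ25].

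### New results

**Theorem 1.** There is $c>0$ such that, for every sufficiently large $n$, some $n$-vertex digraph has girth at least $c\log n\log\log n$ and $\tau\ge n/2$.

**Corollary 2.**

1. For every large $k$, some digraph has $\nu\le\tau^*\le k$ and $\tau=\Omega(k\log k\log\log k)$.
2. The cycle-covering linear programs for directed feedback vertex set and feedback arc set have worst-case integrality gap $\Theta(\log n\log\log n)$.
3. The optimal loss of directed low-diameter decompositions is $\Theta(\log n\log\log n)$, even for unit lengths.

*Proof.* The upper bounds are those cited above. Take a digraph from Theorem 1, with girth $g$. Uniform weights give $\tau^*\le n/g$. This proves the vertex case of (2). It also proves (1), on taking $n$ to be a small constant times $k\log k\log\log k$.

Now replace each vertex by a path with $n$ arcs, entered at its start and left at its end. The new digraph has $n(n+1)$ vertices, at most $2n^2$ arcs, and girth at least $gn$. Every feedback arc set has at least $n/2$ arcs, whereas the fractional optimum is at most $2n/g$.

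For $\Delta=gn/3$, a low-diameter decomposition of this digraph must remove a feedback arc set. Thus $n/2\le 2n^2L/\Delta$, so $L\ge g/12$. ∎

### Method and credits

We use the *dominance sequences* at the centre of the tree-embedding construction of Blelloch, Gu and Sun [BGS16], which go back to Cohen [Coh97]. Under one random priority order, the top-priority points of all the balls around a given point take only logarithmically many values.

In Section 2 we apply this idea to intervals of a topological order. It converts a nested family of feedback problems into a single digraph, while losing only a constant factor in the fraction of vertices that must be deleted. Section 4 constructs a hard nested family. Its analysis rests on an inequality for partitions of a grid, stated in Section 3 and proved in Section 5.

Several other ingredients adapt classical ideas. The counters in Section 2 resemble progress measures for parity games. Section 5 uses Edmonds' tight-set argument for polymatroids, a version of the filling scheme from ergodic theory, and stopping arguments in the style of Lenglart and of Kabanov, Liptser and Shiryaev. The only substantial external theorem needed is the expansion of $SL_2(\mathbb F_p)$.

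Throughout, $\mu$ denotes uniform probability measure and $\mathrm{TV}$ denotes total variation distance. Vectors are compared coordinatewise.

## 2. From nested systems to digraphs

A *nested system* on a finite set $V$ consists of arc sets $E_1\supseteq\dots\supseteq E_m$, each containing all loops, and sets $E_k^*\subseteq E_k$ of *special arcs*.

A *bad walk of level $k$* is a closed walk in $(V,E_k)$ that uses an arc of $E_k^*$. A *blocker* is a subset of $V$ meeting all bad walks of all levels.

**Lemma 3.** Suppose that every bad walk has length at least $g$ and every blocker has density at least $\delta$. For every integer $s\ge1$, there is a digraph on $n=|V|(2s+1)^m$ vertices with girth at least $g$ and
$$\frac{\tau}{n}\ge\frac17\left(\delta-\frac{2m(1+\ln n)}s\right).$$

*Proof.* Put $Q=2s+1$ and take the vertex set $V\times[Q]^m$. Include an arc of level $k$ from $(x,w)$ to $(x',w')$ if $w'_{<k}=w_{<k}$ and either

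- $xx'\in E_k$ and $w'_k>w_k$, or
- $xx'\in E_k^*$.

Given a cycle, assign a level to each arc and let $k$ be the least level. Unless a special arc of level $k$ is used, $w_k$ never decreases and sometimes increases, which is impossible. So the cycle projects to a bad walk and has length at least $g$.

Let $F$ be a feedback vertex set. Number the other vertices in topological order, using numbers in $[n]$. For a prefix $p$ of a word in $[Q]^m$, put
$$Z_p=\{x:(x,w)\in F\text{ for every }w\text{ extending }p\}.$$

Fix $k$ and $p\in[Q]^{k-1}$, and consider $x\notin Z_p$. Call $i\in[Q]$ a *hole* of $x$ if $x\in Z_{pi}$. If $i$ is not a hole, let $f_x(i)$ be the number of some surviving vertex $(x,w)$ with $w$ extending $pi$. Whenever both sides are defined,
$$f_x(i)<f_{x'}(i')\quad\text{if }(xx'\in E_k\text{ and }i<i')\text{ or }xx'\in E_k^*.\tag{1}$$
In particular, $f_x$ is increasing.

Choose a uniformly random priority order on $[n]$. For $a\in[s+1]$ such that neither $a$ nor $a+s$ is a hole, let $\lambda_x(a)$ be the top-priority element of $[f_x(a),f_x(a+s)]$.

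Moving both ends of an interval to the right cannot move its top-priority element to the left, since the two elements would then lie in both intervals. Thus $\lambda_x$ is nondecreasing.

For fixed $x$, these intervals pairwise intersect, so they have a common point. Each $\lambda_x(a)$ is a priority record when $[n]$ is read leftwards or rightwards from that point. In other words, it belongs to one of two dominance sequences. The $i$-th element read is a record with probability $1/i$. Hence $\lambda_x$ changes value at most $2(1+\ln n)$ times in expectation.

Choose $a\in[s]$ uniformly. Call $x\notin Z_p$ *stable* if none of $a,a+1,a+s,a+s+1$ is a hole and $\lambda_x(a)=\lambda_x(a+1)$. Each hole rules out at most two values of $a$. So we can fix the random choices in such a way that the set $X_p$ of unstable points satisfies
$$|X_p|\le\frac2s\sum_{i\in[Q]}|Z_{pi}\setminus Z_p|+\frac{2(1+\ln n)}s|V|.$$

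For an arc $xx'\in E_k$ between stable points, (1) gives
$$\lambda_x(a)\le\lambda_{x'}(a+1)=\lambda_{x'}(a).$$
For a special arc it gives $\lambda_x(a)\le f_x(a+s)<f_{x'}(a)\le\lambda_{x'}(a)$. Therefore $Z_p\cup X_p$ meets every bad walk of level $k$.

For every $w\in[Q]^m$, the set $Z_w\cup\bigcup_kX_{w_{<k}}$ is consequently a blocker. Average over $w$. We have $\mathbb E\mu(Z_w)=\mu(F)$ and $2Q/s\le6$, and the sets $Z_{w_{\le k}}\setminus Z_{w_{<k}}$ are disjoint subsets of $Z_w$. Thus
$$\delta\le7\mu(F)+2m(1+\ln n)/s.\qquad∎$$

## 3. An inequality for grid labelings

Let $B\ge6000$ and $S\ge1$ be integers, and put $m=B^S$ and $T=m^2$. Identify $[m]$ with the leaves, in order, of the complete $B$-ary tree. A *node* is identified with its interval of leaves. Write $k\vee l$ for the smallest node containing $k$ and $l$.

Define integer vectors $y_j=(y_{jk})_{k\in[m]}$ by
$$y_{jk}=\begin{cases}m/|k\vee j|&k<j,\\0&k\ge j.\end{cases}$$

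The *blocks of $j$* are the left siblings of the nodes containing $j$. They partition $[j-1]$, and fewer than $B$ of them have any given height. On a block $W$, all entries of $y_j$ equal
$$y_W:=\frac m{B|W|}.$$
A node $W$ is a block of at most $B|W|=m/y_W$ indices $j$. Summing one height at a time gives
$$\sum_ky_{jk}\le Sm,\qquad\sum_{j,k}y_{jk}=\frac{B-1}{2B}Sm^2\ge\frac{Sm^2}3.\tag{2}$$

A *labeling* is a tuple $\pi=(\pi_1,\dots,\pi_m)$ of nondecreasing functions $\pi_l:[T]^l\to\mathbb Z$. We also regard $\pi_l$ as a function on $[T]^m$ that ignores the later coordinates.

A grid edge $\{x,x+e_k\}$ is *first cut by $l$* if $l$ is the least index for which $\pi_l$ differs at its ends. Let $d_{kl}$ be the number of edges in direction $k$ first cut by $l$, divided by $T^m$. Put
$$\operatorname{per}(\pi)=m/T+\sum_{k\le l}d_{kl}.$$

Two labelings $\pi,\pi'$ are *$j$-close* if, for every $l<j$,
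$$\pi'_l(x)\le\pi_l(x+y_j)\quad\text{and}\quad\pi_l(x)\le\pi'_l(x+y_j)$$
whenever the first $l$ coordinates of $x$ and $x+y_j$ lie in $[T]$.

**Proposition 4.** For every $\varepsilon\in(0,1)$ there are $B$ and $C$ such that the following holds for all large $S$. Every labeling $\pi$ can be assigned numbers $c_j(\pi)\ge0$ with
$$\sum_{j=1}^mc_j(\pi)\le Cm\operatorname{per}(\pi),$$
so that, whenever $\pi,\pi'$ are $j$-close and $x\in[T]^m$ is uniform,
$$\mathrm{TV}\big(\operatorname{law}\pi_{<j}(x),\ \operatorname{law}\pi'_{<j}(x)\big)\le\varepsilon+c_j(\pi)+c_j(\pi').$$

The point is that $C$ does not depend on $S$. The two labelings may disagree at nearly every point, but the resulting changes in the volumes of the label classes mostly cancel.

## 4. The construction

Give $\Gamma=SL_2(\mathbb F_p)$ the four generators $\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm1&1\end{smallmatrix}\right)$, and write $|\gamma|$ for word length.

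By Selberg's theorem, the Cayley graphs are expanders [Lub94, §4.4]. Precisely, there is an absolute $\kappa\in(0,1)$ such that at least $4\kappa|Z|$ edges leave every $Z\subseteq\Gamma$ with $|Z|\le|\Gamma|/2$. Applying this to level sets, every $f\ge0$ supported on at most half of $\Gamma$ satisfies
$$\kappa\sum_\gamma f(\gamma)\le\sum_\gamma\mathbb E_s\big(f(\gamma)-f(\gamma s)\big)_+,\tag{3}$$
where $s$ is a uniform generator.

Take $B,C$ from Proposition 4 with $\varepsilon=\kappa/20$. Let $S$ be large and put
$$h=m^2,\qquad\Omega=[mT]^m,\qquad N=m^2|\Omega|,\qquad g=hSm^2/6.$$
Then $Ng\le2^h$. Choose a prime $p$ between $3\cdot16^h$ and $6\cdot16^h$.

There is $\theta\in\Gamma$ such that
$$|\sigma^{-1}\theta^i\sigma|\ge h\qquad\text{for all }\sigma\in\Gamma\text{ and }1\le i\le2^h.\tag{4}$$
Indeed, try $\theta=\operatorname{diag}(a,a^{-1})$. Elements of word length less than $h$ have at most $4^h$ different traces. For each such trace $t$ and each $i$, the equation $a^i+a^{-i}=t$ has at most $2i$ solutions. This excludes at most $2\cdot16^h<p-1$ values of $a$.

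**The nested system.** Let $V=\Omega\times\Gamma^m$. Put the arc $(x,\sigma)\to(x',\sigma')$ in $E_k$ if there are integers $0\le i_j\le N$ and elements $\gamma_j\in\Gamma$ with
$$\sigma'_j=\theta^{i_j}\sigma_j\gamma_j\quad(j\in[m]),\qquad x'_l\le x_l+1-m\sum_jy_{jl}|\gamma_j|\quad(l\le k).\tag{5}$$
One can think of $x_l$ as a battery. It recharges by one unit per step and pays for right multiplications in the group coordinates.

Let $\theta_j$ be the permutation of $V$ that multiplies $\sigma_j$ on the left by $\theta$. The special arcs of level $k$ are
$$z\to\Big(\prod_{j\in J}\theta_j\Big)z,\qquad\text{where }z\in V,\quad J\subseteq[m],\quad\sum_{j\in J}y_{jk}\ge Sm/6.$$

**Lemma 5.** Every bad walk has length at least $g$.

*Proof.* Suppose a bad walk of level $k$ has length $\ell<g$, and let $J$ belong to one of its special arcs. For $j\in J$, the exponents $i_j$ along the walk sum to a number between 1 and $Ng$. Since $\sigma_j$ returns to its initial value, (4) shows that the lengths $|\gamma_j|$ sum to at least $h$. Summing the inequality for $x_k$ in (5) now gives $\ell\ge mh\sum_{j\in J}y_{jk}\ge g$, a contradiction. ∎

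**Lemma 6.** Every blocker has density at least $c_0/m$, where $c_0=\min\{1/100,\kappa/(200C)\}$.

*Proof.* Suppose $F$ is a blocker with $\mu(F)<c_0/m$, and put $U=V\setminus F$.

*Step 1: labels.* Number the strong components of $(V,E_k)[U]$ by distinct positive integers, so that the number $r_k(z)$ never increases along an arc.

Write $z\rightsquigarrow_kz'$ if (5) holds with all $i_j=0$ and without the term $+1$. This relation is reflexive and transitive. For $z\in V$, define
$$\pi_k(z)=\max\{r_k(z'):z'\in U,\ z\rightsquigarrow_kz'\},$$
with value 0 if the set is empty.

For fixed $\sigma$, the function $\pi_k(x,\sigma)$ is nondecreasing and depends only on $x_{\le k}$. The term $+1$ in (5) gives
$$\pi_k(x',\sigma)=r_k(x,\sigma)\quad\text{if }(x,\sigma)\in U\text{ and }x\le x'\le x+\mathbf1.\tag{6}$$

For $b\in[m]^m$, define a labeling of $[T]^m$ by
$$\pi^{b,\sigma}(v)=\pi(b+m(v-\mathbf1),\sigma).$$
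If $\sigma'$ comes from $\sigma$ by multiplying $\sigma_j$ on the right by a generator, transitivity shows that $\pi^{b,\sigma}$ and $\pi^{b,\sigma'}$ are $j$-close.

*Step 2: the perimeter is small.* Let $U_0=U$, and let $U_k=U_{k-1}\cup((U_{k-1}+e_k)\cap V)$, where $e_k$ acts on $x$. By (6), $\pi(z)=\pi(z+e_k)$ whenever $z\in U_{k-1}$ and $z+e_k\in V$.

So if $\pi(z)\ne\pi(z+me_k)$, then either $z\in F$ or one of $z+e_k,\dots,z+me_k$ lies in $U_k\setminus U_{k-1}$. The sets $U_k\setminus U_{k-1}$ are disjoint subsets of $F$. Summing over $k$ gives
$$\mathbb E_{b,\sigma}\operatorname{per}(\pi^{b,\sigma})\le1/m+2m\mu(F)\le1/m+2c_0.$$

*Step 3: most labels are spread.* A *$j$-fiber* is a subset of $V$ obtained by fixing all $\sigma_i$ with $i\ne j$. Call $z$ *$j$-spread* if its label $\pi_{<j}(z)$ occurs in its $j$-fiber for more than half of the values of $\sigma_j$. Let $q_j$ be the density of points that are not $j$-spread.

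In each fiber, apply (3) to the probability over $x$ of each non-spread label, viewed as a function of $\sigma_j$. Summing over labels bounds $\kappa q_j$ by the average total variation distance between the laws of $\pi_{<j}$ at adjacent values of $\sigma_j$. By Proposition 4 and convexity in $b$,
$$\frac1m\sum_jq_j\le\frac{\varepsilon+2C(1/m+2c_0)}\kappa\le\frac1{10}.\tag{7}$$

*Step 4: $\theta_j$ usually preserves spread labels.* Let $R_j$ be the set of $j$-spread points $z\in U$ such that $\theta_jz\in U$ and $\pi_{<j}(\theta_jz)=\pi_{<j}(z)$. We claim that the $j$-spread points outside $R_j$ have density at most
$$\beta:=2\mu(F)+2|\Omega|/N.$$

A fiber has at most $2|\Omega|$ spread labels. Fix one, and let $Z$ be its class in the intersection of the fiber with $U$.

Call $z\in Z$ *last* if none of $\theta_jz,\dots,\theta_j^Nz$ lies in $Z$. These $N$-element sets are disjoint for distinct last points. So last points make up at most a $1/N$ fraction of the fiber.

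If $z\in Z$ is not last, there are arcs $z\to\theta_jz\to\theta_j^iz$ at every level, with $\theta_j^iz\in Z$. Labels on $U$ identify strong components, so $\theta_jz\in Z\cup F$. This proves the claim.

*Step 5: a surviving bad walk.* Let $\Theta_j$ act as $\theta_j$ on $R_j$ and as the identity elsewhere. It is injective on the union of $R_j$ and the non-spread points. Therefore it moves the uniform distribution by at most $\beta$ in total variation.

Fix $k$. Start from a uniform $z\in V$ and apply $\Theta_{k+1},\dots,\Theta_m$ in turn. Let $J_k$ be the set of indices at which the point moves. For $j>k$,
$$\Pr[j\notin J_k]\le q_j+(m+1)\beta\le q_j+1/15.$$
By (2) and (7),
$$\sum_k\mathbb E\sum_{j\in J_k}y_{jk}\ge Sm^2\left(\frac13-\frac1{10}-\frac1{15}\right)=\frac{Sm^2}6.$$

For some $k$ and $z$, the initial and final points therefore form a special arc of level $k$. Every move has both ends in $U$ and preserves $r_k$. So this arc lies in a strong component of $(V,E_k)[U]$, contradicting the assumption that $F$ is a blocker. ∎

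**Proof of Theorem 1.** We have $\log|V|=O(m^3)$. Lemma 3 with $s=m^6$ gives a digraph $D$ with $\log|V(D)|=O(m^3)$, girth at least $Sm^4/6$, and $\tau(D)\ge c_0|V(D)|/(8m)$.

Put $t=\lceil8m/c_0\rceil$ and take the $t$-th lexicographic power of $D$. Its vertices are $t$-tuples, and two tuples form an arc if their first differing entries do.

Projecting a cycle to its first nonconstant coordinate shows that the girth does not decrease. In an acyclic set of tuples, the possible next entries after any fixed prefix form an acyclic set of $D$. So every acyclic set has density at most $(1-c_0/(8m))^t\le1/e$. The power has $n_S$ vertices, where $\log n_S=O(m^4)$.

Given a large $n$, choose the largest $S$ with $n_S\le\sqrt n$. Since $B$ is constant, $\log n=O(m^4)$ and $\log\log n=O(S)$. Take $\lfloor n/n_S\rfloor$ disjoint copies and add isolated vertices. The girth is $\Omega(\log n\log\log n)$, and $\tau\ge(1-1/e)(n-\sqrt n)\ge n/2$. ∎

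## 5. Proof of Proposition 4

Put $\eta=\varepsilon^2/6$ and fix an integer $B\ge\max\{6000,512/\eta\}$. In this section, $C$ denotes constants depending only on $\varepsilon$.

The plan is to move the mass of each labeling, without changing its labels, onto points where the two labelings agree. We then show that the two resulting distributions are close.

Adding a scalar to a point means adding it to every coordinate. The *staircase* from $u$ to $u+y$ increases the coordinates by $y$, one coordinate after another. Each grid edge lies on at most $y$ such staircases.

### 5.1 Charging the perimeter to points

Fix a labeling $\pi$ and a node $A$. An *$A$-segment* is a maximal run of consecutive points of $[T]^{\max A}$, in one direction $k\in A$, on which $\pi_{\le\max A}$ is constant. Segments of different directions are counted separately, even if they are single points.

Let $N_A(Z)$ count the $A$-segments meeting $Z$. This function is submodular, and $N_{[m]}([T]^m)=T^m\operatorname{per}(\pi)$.

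Call $a:[T]^{\max A}\to\mathbb R_{\ge0}$ *$A$-admissible* if
$$a(Z):=\sum_{x\in Z}a(x)\le N_A(Z)\quad\text{for every }Z.$$
A set is *tight* if equality holds. We use two facts.

**(A1)** If $A_1,\dots,A_t$ are disjoint descendants of $A$ and $a_i$ is $A_i$-admissible, then $\sum_i a_i$ is $A$-admissible.

Indeed, after the coordinates beyond $A_i$ are fixed, the $A$-segments with direction in $A_i$ refine the $A_i$-segments. Distinct $A_i$ use distinct directions.

**(A2)** An admissible function bounded by $\lambda$ can be increased to an admissible function that is bounded by $\lambda$ and equals $\lambda$ outside some tight set. We call this *saturating at $\lambda$*.

To prove this, take a maximal such increase. Every point with value below $\lambda$ lies in a tight set, and unions of tight sets are tight by submodularity.

Working upwards from the leaves, obtain $a_A$ by saturating the sum of the children's functions at $|A|/m$. At a leaf, start from zero. Let $G_A$ be the resulting tight set.

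For a non-root node $W$ and a node $A\subseteq W$, obtain $\hat a_{A,W}$ by saturating $a_A$ at $1/(8y_W)$. Define
$$\zeta_{A,W}=16y_W(\hat a_{A,W}-a_A)\in[0,2],\qquad Z_{W,r}=\sum_{A\text{ at depth }r\text{ in }W}\zeta_{A,W},$$
$$Y_W=\sum_{r\ge0}2^{-r}\min(1,Z_{W,r})\le2,\qquad X_j=\sum_{W\text{ a block of }j}Y_W.$$
We regard all of these as functions of a uniform $x\in[T]^m$.

**Lemma 7.** $\sum_j\mathbb E\min(1,X_j)\le65m\operatorname{per}(\pi)$.

*Proof.* Call $j$ *exceptional at $x$* if $x\notin G_R$ for some node $R\ni j$. The maximal such nodes are disjoint and satisfy $|R|=ma_R(x)$. So at most $ma_{[m]}(x)$ indices are exceptional, which is at most $m\operatorname{per}(\pi)$ in expectation.

Fix $r$ and a node $R$ of height at least $r+1$. In the next display, $W$ ranges over the children of $R$, and $A$ over the nodes at depth $r$ in $W$. By (A1), the tightness of $G_R$, and $a_R\ge\sum a_A$,
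$$\mathbb E\Big[\mathbf1_{G_R}\sum_{W,A}(\hat a_{A,W}-a_A)\Big]\le\mathbb E\Big[a_R-\sum_{W,A}a_A\Big].$$
Summed over $R$, the right side telescopes to at most $(r+1)\operatorname{per}(\pi)$.

If $j$ is not exceptional, then $x\in G_R$ for the parent $R$ of each of its blocks. Each $W$ is a block of at most $m/y_W$ indices. The nonexceptional indices therefore contribute at most
$$16m\sum_r2^{-r}(r+1)\operatorname{per}(\pi)=64m\operatorname{per}(\pi).\qquad∎$$

### 5.2 Routings

Fix a non-root node $W$ and write $y=y_W$. For $A$ at depth $r$ in $W$, put
$$\delta_A=8y|A|/m=8B^{-r-1}.$$
Fix the coordinates before $A$, and let $\phi_A=(\pi_l)_{l\in A}$, regarded as a function on $[T]^A$. An edge or path is *monochromatic* if $\phi_A$ is constant on it.

A *routing into $K\subseteq[T]^A$* gives nonnegative weights to monochromatic paths ending in $K$, subject to three conditions:

1. The paths starting at any point have total weight at most 1. Each point of $K$ has its trivial path with weight 1.
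2. The total weight $w(u)$ of paths ending at $u$ is at most $e^{\delta_A}$.
3. The total weight of paths using any edge is at most $8e^{\delta_A}y$, which is at most $16y$.

Thus $1\le w\le1+2\delta_A$ on $K$, and $w=0$ elsewhere. The *loss* of the routing is $1-\mathbb Ew$.

Routings correspond to flows with supplies at most 1 outside $K$ and sink capacities $e^{\delta_A}-1$ on $K$. By augmenting paths, any routing can be turned into an *optimal* one, meaning one of minimum loss, without decreasing $w$ anywhere.

Define the *core*
$$O=\{q:q\pm2y\in[T]^A,\ \phi_A(q-2y)=\phi_A(q+2y)\}.$$

**Lemma 8.** The optimal loss is at most $\mu([T]^A\setminus K)$. It is also at most $\mathbb E\zeta_{A,W}+2\mu(O\setminus K)$, where the expectation is over $[T]^A$.

*Proof.* Trivial paths give the first bound. For the second, we first show that every $M\subseteq[T]^A$ satisfies
$$|M\setminus O|\le4yN_A(M).\tag{8}$$

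For each direction in turn, move a point of $M$ to the $2y$-th next point of $M$ on its segment. Each move is a partial injection, undefined at no more than $2y$ points of each segment meeting $M$. So the composition is defined at all but $2yN_A(M)$ points $q$. Where it is defined, it ends at a point at least $q+2y$ with the same label. Monotonicity then gives $\phi_A(q+2y)=\phi_A(q)$. The same argument downwards proves (8).

Write $\hat a=\hat a_{A,W}$, and let $G$ be its tight set restricted to our copy of $[T]^A$. The restriction is tight because that copy is a union of segments.

For $Z\subseteq[T]^A$, let $\partial Z$ count the monochromatic edges leaving $Z$, and put $M=Z\cap G$. A segment meeting $M$ either contains such an edge or misses $G\setminus Z$. Hence
$$N_A(M)\le\partial Z+N_A(G)-N_A(G\setminus Z)\le\partial Z+\hat a(M).$$
Combining this with (8) and $4y\hat a\le1/2$ gives
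$$|M\setminus O|\le8y\,\partial Z+8y\,\hat a(M\cap O).$$

By max-flow min-cut, we can send one unit from every point of $G\setminus O$ to $G\cap O$, with capacity $8y$ on monochromatic edges and sink capacities $8y\hat a$.

Reduce the amount received at each sink to at most $8ya_A\le\delta_A$. This loses at most $\zeta_{A,W}$ at each point of $G$. Each point outside $G$ has $\zeta_{A,W}\ge1$, which pays for its own mass. Adding trivial paths gives a routing into $O$ with loss at most $\mathbb E\zeta_{A,W}$.

Finally, delete the paths ending in $O\setminus K$, and replace the paths starting in $K$ by trivial paths of weight 1. The loss increases by at most $2\mu(O\setminus K)$. ∎

### 5.3 One block

Take two labelings $\pi,\pi'$. For each, fix the coordinates before $W$, possibly to different values. Their components in $W$ give functions $\phi,\phi'$ on $[T]^W$. Probabilities in this subsection refer to a uniform $u\in[T]^W$, and primed quantities refer to $\pi'$.

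Call $u$ *tied through $l$* if $u_k+y\le T$ and
$$\phi_k(u)=\phi_k(u+y)=\phi'_k(u)=\phi'_k(u+y)$$
for every $k\in W$ with $k\le l$. Let $K$ be the set of points tied through all of $W$.

Call $u$ *violating* if $u+y\notin[T]^W$ or one of the inequalities
$$\phi'(u)\le\phi(u+y),\qquad\phi(u)\le\phi'(u+y)\tag{9}$$
fails. Let $\mathrm{viol}$ be the density of violating points.

Let $D_r$ be $T^{-|W|}$ times the number of edges of $[T]^W$ whose direction $k$ and first cutting index $l$ under $\phi$ have $k\vee l$ at depth at most $r$ in $W$. Writing $\mathrm{ht}(W)$ for the height of $W$, put
$$\Xi=\mathbb EY_W+y\sum_{r=0}^{\mathrm{ht}(W)}2^{-r}D_r.$$

**Lemma 9.** There are routings into $K$ for $\phi$ and $\phi'$ whose endpoint weights satisfy
$$1-\mathbb E\sqrt{ww'}\le128B^{-2}2^{-\mathrm{ht}(W)}+C(\mathrm{viol}+\Xi+\Xi').$$

*Proof.* Let $A\subseteq W$ be a node, and let $z$ be a tied value of the coordinates of $W$ before $A$. We consider routings on $[T]^A$ into the set of $q$ for which $(z,q)$ is tied through $A$. Let $f_A(z),f'_A(z)$ be the optimal losses, extended by zero to untied $z$. Put
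$$F_r=\sum_{A\text{ at depth }r}\mathbb E(f_A+f'_A).$$

*Step 1: bounding the losses.* Suppose $z$ is tied and $q$ is in the core of $\phi_A(z,\cdot)$. Assume further that:

- (a) replacing $z$ by $z+y$ changes neither $\phi_A$ nor $\phi'_A$ at $q$, $q+y$ or $q+2y$;
- (b) the components in $A$ of (9) hold at $(z,q-y)$ and $(z,q+y)$.

With $c=\phi_A(z,q)$, we then have
$$\begin{aligned}c=\phi_A(z,q-y)&\le\phi'_A(z+y,q)=\phi'_A(z,q)\\&\le\phi'_A(z+y,q+y)=\phi'_A(z,q+y)\le\phi_A(z+y,q+2y)=c.\end{aligned}$$
Thus $(z,q)$ is tied through $A$.

If (a) fails, one of the three staircases from $z$ to $z+y$ has an edge first cut by an index in $A$. Earlier indices cannot cut it, because $z$ is tied. Summed over $A$ at depth $r$, this has probability at most $3y(D_r+D'_r)$.

If (b) fails, one of the two shifted points is violating and first ceases to be tied in $A$. For each choice of sign, these sets of shifted points are disjoint for different $A$ at depth $r$. The total probability is therefore at most $2\,\mathrm{viol}$.

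Let $\chi_A$ indicate that the sum of $\zeta_{A',W}$ over the earlier nodes $A'$ at depth $r$ is less than 1. It depends only on $z$, and
$$\sum_A\chi_A\zeta_{A,W}\le3\min(1,Z_{W,r}).$$
Use the second bound of Lemma 8 when $\chi_A=1$, and the first bound when $\chi_A=0$. A point first ceases to be tied at most once, so the terms with $\chi_A=0$ total at most $\Pr[Z_{W,r}\ge1]$. Arguing symmetrically for $\phi'$ gives
$$F_r\le C\Big(\mathrm{viol}+y(D_r+D'_r)+\mathbb E\min(1,Z_{W,r})+\mathbb E\min(1,Z'_{W,r})\Big).\tag{10}$$

*Step 2: choosing the routings.* We choose optimal routings from the leaves upwards. Regard their endpoint weights $w_A,w'_A$ as functions on $[T]^W$, equal to zero at points not tied through $A$. At leaves, make any choice.

Suppose $A$ has children $A_1,\dots,A_B$, and abbreviate their weights and losses by $w_i$ and $f_i$. Compose their routings: move the coordinates in $A_1$, then those in $A_2$ using the routing for the new prefix, and so on. Multiply the path weights.

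The endpoint weight is $\tilde w=\prod_iw_i$, and the expected loss is at most $2\sum_i\mathbb Ef_i$. An edge with direction in $A_i$ has load at most
$$\Big(\prod_{i'<i}w_{i'}\Big)8e^{\delta_{A_i}}y\le8e^{\delta_A}y.$$
So conditions 1–3 hold.

A composed path can fail to be monochromatic only at an edge with direction $k$ and first cutting index $l$ satisfying $k\vee l=A$. Delete these paths, and let $\rho_A$ be their total weight over all prefixes, normalized as a fraction of the uniform mass. The load bound gives $\sum_{A\text{ at depth }r}\rho_A\le16yD_r$.

Augment what remains to an optimal routing, with endpoint weight $w_A$. Then $\mathbb E|w_A-\tilde w|\le2\rho_A+2\sum_i\mathbb Ef_i$. Also $|w_A-\tilde w|\le2\delta_A$ everywhere, so
$$\mathbb E(w_A-\tilde w)^2\le4\delta_A\Big(\rho_A+\sum_i\mathbb Ef_i\Big).\tag{11}$$
Do the same for $\phi'$.

*Step 3: cancellation.* Put $\xi_i=w_i-w'_i$. It depends only on coordinates up to the end of $A_i$. Its conditional mean given the coordinates before $A_i$ is $\bar\xi_i=f'_i-f_i$, and $|\bar\xi_i|\le2\delta_A/B$.

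Telescoping the difference of the two products gives
$$|\tilde w-\tilde w'|\le\Big|\sum_i(\xi_i-\bar\xi_i)\Big|+\sum_i|\bar\xi_i|+2\delta_A\sum_i|\xi_i|.$$
The terms $\xi_i-\bar\xi_i$ are orthogonal, and $2\delta_A\sqrt B\le1$. Thus the first and third terms each have $L^2$ norm at most $(\sum_i\mathbb E\xi_i^2)^{1/2}$. The second has mean square at most $2\delta_A\sum_i\mathbb E(f_i+f'_i)$.

Set $H_r=\sum_{A\text{ at depth }r}\mathbb E(w_A-w'_A)^2$. These bounds, (11), and $(a+b)^2\le2a^2+2b^2$ give
$$H_r\le8H_{r+1}+CB^{-r}\big(F_{r+1}+y(D_r+D'_r)\big).$$
At the leaves, where $r=\mathrm{ht}(W)$, we have $H_r\le B^r(16B^{-r-1})^2$. Unrolling the recurrence, using $8/B\le1/2$ and (10), yields
$$H_0\le256B^{-2}2^{-\mathrm{ht}(W)}+C(\mathrm{viol}+\Xi+\Xi').$$

Finally, take $w=w_W$ and $w'=w'_W$. Then
$$1-\mathbb E\sqrt{ww'}=\tfrac12F_0+\tfrac12\mathbb E(\sqrt w-\sqrt{w'})^2\le\tfrac12(F_0+H_0),$$
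and (10) bounds $F_0$. ∎

### 5.4 All the blocks

Let $\pi,\pi'$ be $j$-close, and list the blocks of $j$ from left to right as $W_1,W_2,\dots$. Subscripts on points now refer to blocks. Adding $y$ means adding $y_{W_t}$ in each block $W_t$.

**Two experiments.** We define sequential experiments $\mathbb P$ and $\mathbb P'$. A successful step $t$ records two paths in $[T]^{W_t}$, from $v_t$ and $v'_t$ respectively to a common endpoint $u_t$. The *track* of that step for $\pi$ is its path from $v_t$, followed by the staircase from $u_t$ to $u_t+y$. The track for $\pi'$ is defined likewise.

Suppose the first $t-1$ steps have succeeded. Call $q\in[T]^{W_t}$ *defective for $\pi$* if, for some $s<t$, some $i\in\{0,1\}$, and some edge $e$ of the track of step $s$, the edge
$$\big(v_{<s},\ e,\ u_{s+1}+iy,\dots,u_{t-1}+iy,\ q\big)\tag{12}$$
is first cut by an index in $W_t$. Let $\beta_t$ be the density of such $q$. Define $\beta'_t$ similarly.

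Apply Lemma 9 to $W_t$, with prefixes $v_{<t}$ for $\pi$ and $v'_{<t}$ for $\pi'$. From both routings, delete all paths ending at a point $u$ for which $u$ or $u+y$ is defective for either labeling.

Step $t$ of $\mathbb P$ is as follows.

1. Choose $v_t$ uniformly.
2. Choose a path of the first routing that starts at $v_t$, with probability equal to its weight. With the remaining probability, fail and stop.
3. Choose a path of the second routing with the same endpoint, with probability proportional to its weight.

Define $\mathbb P'$ symmetrically, with a different failure symbol.

In $\mathbb P$, the uniform point $v$ can be sampled in advance, and likewise $v'$ in $\mathbb P'$. If all steps succeed, then $\pi_{<j}(v)=\pi'_{<j}(v')$, since the paths are monochromatic and end at tied points. A maximal coupling of the two experiments can agree only on such outcomes. Hence the distance in Proposition 4 is at most $\mathrm{TV}(\mathbb P,\mathbb P')$.

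**Comparing one step.** If $q$ is not defective for $\pi$, no edge of the form (12) is cut by an index up to the end of $W_t$. For indices in $W_s$, this holds because the track is monochromatic. For the intermediate blocks, it holds because their endpoints and shifted endpoints were not defective.

We may therefore replace $v_s$ by $u_s+iy$ for $s=t-1,\dots,1$ in turn. This gives
$$\pi_l(v_{<t},q)=\pi_l(u_{<t}+iy,q)\qquad(l\in W_t,\ i\in\{0,1\}).$$
The same holds for $\pi'$. By $j$-closeness, (9) holds at $q$ whenever $q$ and $q+y$ lie in the grid and are defective for neither labeling. Thus
$$\mathrm{viol}\le2(\beta_t+\beta'_t)+1/m.$$

The *affinity* of distributions $p,p'$ is $\sum\sqrt{pp'}$. For the two conditional distributions of step $t$, it equals $\mathbb E\sqrt{ww'}$ after the deletions. The deletions reduce this quantity by at most $4(\beta_t+\beta'_t)$. By Lemma 9, the affinity is at least $1-\eta_t-\alpha_t-\alpha'_t$, where
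$$\alpha_t=C(\beta_t+\Xi_t),\qquad\alpha'_t=C(\beta'_t+\Xi'_t),\qquad\eta_t=128B^{-2}2^{-\mathrm{ht}(W_t)}+C/m.$$
For large $S$, we have $\sum_t\eta_t\le256/B+CBS/m\le\eta$.

**Comparing the experiments.** The numbers $\alpha_t,\alpha'_t$ are known before step $t$. After a failure, set them and their constituent terms to zero. We claim that
$$\mathrm{TV}(\mathbb P,\mathbb P')\le\varepsilon+\mathbb P\Big[\sum_t\alpha_t>\eta\Big]+\mathbb P'\Big[\sum_t\alpha'_t>\eta\Big].\tag{13}$$

Modify the experiments from the first step at which either running sum, including that step, exceeds $\eta$. From then on, let both follow $\mathbb P'$ if the unprimed sum exceeds $\eta$, and let both follow $\mathbb P$ otherwise. The two modifications cost at most the two probabilities in (13).

Along every history of the modified experiments, the deficits of the step affinities sum to at most $3\eta$. By backward induction, the overall affinity is at least $1-3\eta$. Distributions of affinity $a$ have total variation distance at most $\sqrt{1-a^2}$. Here that is at most $\sqrt{6\eta}=\varepsilon$, proving (13).

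It remains to bound the first probability in (13) in terms of $\pi$ alone.

**The defects.** Under $\mathbb P$, the coordinates $v_{<s}$ are uniform. Given the past, a fixed edge lies in the track of step $s$ with probability at most $18y_{W_s}T^{-|W_s|}$. The path contributes $16y_{W_s}$ to this bound and the staircase contributes $2y_{W_s}$. Each later endpoint has conditional density at most $e^{8/B}$ with respect to uniform measure. A union bound in (12) gives
$$\mathbb E\sum_t\beta_t\le b_j:=36\sum_{s<t}y_{W_s}e^{8(t-s)/B}\sum_{k\in W_s,\ l\in W_t}d_{kl}.$$

Fix $k<l$ and put $R=k\vee l$. If $k\in W_s$ and $l\in W_t$ with $s<t$, then $R$ is the parent of $W_s$, so $y_{W_s}=m/|R|$.

Suppose the parent of $W_t$ has depth $r$ in $R$. It contains both $l$ and $j$, so there are at most $|R|B^{-r}$ choices of $j$. Also $t-s\le B(r+1)$. Since $B\ge2e^8$,
$$\sum_jb_j\le36m\sum_{r\ge0}B^{-r}e^{8(r+1)}\sum_{k,l}d_{kl}\le Cm\operatorname{per}(\pi).\tag{14}$$

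**The terms $D_r$.** Their expected contribution to $\sum_t\Xi_t$ is at most
$$b_j^*:=\sum_ty_{W_t}\sum_{r\ge0}2^{-r}\sum_{\substack{k\le l\text{ in }W_t\\k\vee l\text{ at depth}\le r}}d_{kl}.$$
For fixed $r$, a pair $(k,l)$ is counted for at most $r+1$ nodes $W$. Each such node is a block of at most $m/y_W$ indices. Therefore
$$\sum_jb_j^*\le4m\operatorname{per}(\pi).\tag{15}$$

**The terms $Y_W$.** The remaining part of $\Xi_t$ is $\mathbb E[Y_{W_t}(v)\mid v_{<t}]$. Let $\chi_t$ indicate that $\sum_{s<t}Y_{W_s}(v)<1$. It depends only on $v_{<t}$, and
$$\sum_t\chi_tY_{W_t}\le3\min(1,X_j).$$
If $X_j<1$, all $\chi_t$ equal 1. Markov's inequality now gives
$$\begin{aligned}\mathbb P\Big[\sum_t\alpha_t>\eta\Big]&\le\Pr[X_j\ge1]+\eta^{-1}\mathbb E\sum_t\chi_t\alpha_t\\&\le C\big(b_j+b_j^*+\mathbb E\min(1,X_j)\big).\end{aligned}$$

Define $c_j(\pi)$ to be the last expression, which depends only on $\pi$ and $j$. By (14), (15) and Lemma 7, we have $\sum_jc_j(\pi)\le Cm\operatorname{per}(\pi)$. The same argument applies to $\mathbb P'$ and $\pi'$. Together with (13), this proves Proposition 4 and completes the proof of Theorem 1. ∎
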